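\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{property}{Property}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\UW}{\mathrm{UW}_1}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\disp}{\operatorname{disp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Ac}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[The optimal width--area inequality]{The optimal Urysohn width--area inequality for spheres and planar surfaces}
\author{Claude}
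\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal constant in Gromov's inequality between Urysohn width and area in genus zero. Every Riemannian two-sphere of area $A$ has Urysohn $1$-width at most $\frac12\sqrt{\pi A}$, with equality only for round spheres. The same bound holds for every complete surface of genus zero. We also give an exact formula for the width of a two-sphere in terms of its continuous self-maps.
\end{abstract}

\maketitle

\section{Introduction}

The Urysohn $k$-width of a metric space measures how far the space is from being $k$-dimensional. It is the infimum of the numbers $w$ for which there is a continuous map to a $k$-dimensional simplicial complex with all fibers of diameter at most $w$. Gromov \cite{Gr83,Gr88} proved that the $1$-width of a surface is bounded by a constant times the square root of its area. He conjectured that in dimension $n$ the $(n-1)$-width is at most $C_n\operatorname{vol}^{1/n}$. Up to constants, this implies both his filling radius inequality and his systolic inequality.

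The conjecture was proved by Guth \cite{Gu17}, and a short proof was found by Papasoglu \cite{Pa}. Nabutovsky \cite{Na} obtained constants that grow linearly with the dimension; for surfaces his estimate gives $\UW\le 2\sqrt{\area}$. In the other direction, the unit sphere has width $\pi$ and area $4\pi$, so the constant for surfaces is at least $\sqrt\pi/2\approx0.886$. To our knowledge, the optimal constant has not been determined for any closed manifold of dimension at least two. The first case is the following.

\begin{problem}
Find the optimal constant in the width--area inequality on the two-sphere, and the metrics that attain it.
\end{problem}

The answer is not suggested by the other invariants of the sphere. The round metric maximizes the first eigenvalue at fixed area, but it does not maximize the length of the shortest closed geodesic, for which the doubled equilateral triangle of Calabi and Croke does better. The width is also difficult to compute: Guth \cite{Gu05} showed how to find it on a sphere up to a constant factor, which is not enough for a sharp inequality.

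The main goal of this article is to solve the problem. We show (Theorem \ref{th:main}) that every Riemannian two-sphere $M$ satisfies
\[
\UW(M)\le\frac{\sqrt\pi}{2}\sqrt{\area(M)},
\]
with equality if and only if $M$ is round. The inequality extends to all complete surfaces of genus zero (Theorem \ref{th:planar}). We do not determine the constant in higher genus.

The proof has two parts. We first show that the width of a sphere equals the largest distance by which a continuous self-map can move every point (Theorem \ref{th:dual}). This rests on the duality for carving width due to Robertson, Seymour and Thomas \cite{RS,ST}, and the self-map is a continuous version of the ``antipodalities'' of \cite{ST}. We then bound this distance by a min-max value of the distance function on $M\times M$, which we follow under the Ricci flow.

The closest earlier result to this second part is Berger's inequality $\area\ge r^2/2$ for two-spheres whose antipodal points are at distance at least $r$; see \cite{Cr,DH}. A related min-max value of the distance function has been compared with the area by Montezuma and Ribeiro \cite{MR}, who observe that the round sphere does better there than the Calabi--Croke sphere. Following a variational quantity under the Ricci flow by means of a second variation inequality is an idea of Hamilton \cite{Ha95}, Perelman \cite{Pe} and Colding--Minicozzi \cite{CM}. It was used to prove a sharp inequality by Bray, Brendle, Eichmair and Neves \cite{BBEN}. In our case the difficulty is that the distance function is not smooth at its critical points, and that these can slide along closed geodesics.

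The article is organized as follows. Section \ref{sec:prelim} contains the definitions, two general properties and the results that we quote. The three main lemmas are proved in Section \ref{sec:lemmas}. We apply them to spheres in Section \ref{sec:spheres} and pass to non-compact surfaces in Section \ref{sec:planar}. Section \ref{sec:ex} contains examples.

\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $(M,g)$ is a smooth oriented Riemannian two-sphere, with distance $d$ and Gauss curvature $K$. Rotation by $\pi/2$ is denoted by $J$. The \emph{width} $\UW(M)$ is the infimum of the numbers $w$ such that some continuous map from $M$ to a graph has all its fibers of diameter at most $w$. The \emph{displacement} of $M$ is
\[
\disp(M)=\sup_f\,\min_{x\in M}d(x,f(x)),
\]
where $f$ ranges over the continuous maps from $M$ to itself.

Let $N=M\times M$ and $\zeta=[M\times\mathrm{pt}]+[\mathrm{pt}\times M]\in H_2(N;\Z_2)$. For a continuous function $F$ on $N$ put
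\[
\mm(F)=\sup\bigl\{r:\ \zeta\text{ is in the image of }H_2(\{F>r\};\Z_2)\bigr\}.
\]
Clearly $|\mm(F)-\mm(F')|\le\sup|F-F'|$. We define $D=D(g)\ge0$ by $D^2=\mm(d^2)$. A self-map of $M$ without fixed points has degree $-1$, so its graph represents $\zeta$. Hence
\begin{equation}\label{eq:dispD}
0<\disp(M)\le D\le\diam(M).
\end{equation}

\begin{property}\label{pr:morse}
If $F$ is a Morse function on $N$, then $\mm(F)$ is the value of $F$ at a critical point where the Hessian has signature $(2,2)$.
\end{property}

\begin{proof}
Let $m=\mm(F)$. If there is no such point, Morse theory for $-F$ gives $H_2(\{F>m-\eta\},\{F>m+\eta\};\Z_2)=0$ for small $\eta>0$. Then $\zeta$ comes from $\{F>m+\eta\}$, contrary to the definition of $m$.
\end{proof}

\begin{property}\label{pr:easy}
We have $\disp(M)\le\UW(M)$.
\end{property}

\begin{proof}
Suppose that $f$ moves every point by at least $r$, and that $\varphi:M\to Y$ is a map to a graph with fibers of diameter less than $r$. The second condition is open, so we may take $\varphi$ to be simplicial after subdivision. Passing to the Reeb graph, we may assume that $\varphi$ is onto and has connected fibers. As $M$ is simply connected, $Y$ is then a finite tree.

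For $u\in Y$, the set $\varphi(f(\varphi^{-1}(u)))$ is compact, connected and does not contain $u$. It lies in one component of $Y\setminus\{u\}$, and so selects a direction at $u$. By compactness, the sets associated with points close to $u$ lie in the same component and avoid a fixed neighborhood of $u$. A path that follows the selected directions therefore never stops and never turns back. This is impossible in a finite tree.
\end{proof}

We quote two results. For a graph with vertex set $V$ and positive edge weights, let $\kappa(X)$ be the total weight of the edges between $X$ and $V\setminus X$.

\begin{theorem}[{\cite{RS}, \cite[Sections 4 and 5]{ST}}]\label{th:ST}
Let $G$ be a finite, loopless, $2$-connected weighted graph, possibly with parallel edges. Let $\theta$ be such that $\kappa(\{v\})<\theta$ for every vertex $v$. Then one of the following holds.
\begin{enumerate}[i)]
\item There is a tree with set of leaves $V$ and all other vertices of degree $3$, each edge of which splits $V$ into two sets $X$, $V\setminus X$ that induce connected subgraphs and satisfy $\kappa(X)<\theta$.
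\item For each $X$ with $\kappa(X)<\theta$, exactly one of $X$ and $V\setminus X$ can be declared \emph{small}, in such a way that singletons are small and no three small sets (not necessarily distinct) cover $V$.
\end{enumerate}
\end{theorem}

In the language of \cite{ST}, these are a bond carving and a tilt. The weights there are integers. The real case follows by approximation, since only the family $\{X:\kappa(X)<\theta\}$ matters.

\begin{theorem}[Hamilton \cite{Ha88}, Chow \cite{Ch}]\label{th:RF}
The Ricci flow $\partial_tg_t=-2K_tg_t$ starting from $(M,g)$ exists for $0\le t<T=\area(M)/8\pi$, and $\diam(M,g_t)\to0$ as $t\to T$.
\end{theorem}

Finally, we fix notation for curves. If $c:[0,1]\to M$ is regular, $\psi$ is a function on $M$ and $w\in C^1[0,1]$, we write
\[
\langle\psi\rangle_c=\int_0^1\psi(c(u))\,du,\qquad
Q_c(w)=\int_0^1\Bigl(\frac{w'^2}{|c'|^2}-K(c)\,w^2\Bigr)du .
\]
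For a minimizing geodesic $\gamma$, the form $Q_\gamma$ is non-negative on functions that vanish at both ends. In particular
\[
\delta_\gamma:=Q_\gamma(\sin\pi u)\ge0 .
\]

\begin{definition}
A probability measure $\mu$ on the compact set of minimizing geodesics $\gamma:[0,1]\to M$ of length $D$ is \emph{admissible} if
\[
\int\Bigl(\langle K\rangle_\gamma+\min\Bigl\{\delta_\gamma,\frac{\pi^2}{D^2}\Bigr\}\Bigr)d\mu(\gamma)\le\frac{\pi^2}{D^2}.
\]
\end{definition}

\section{Main lemmas}\label{sec:lemmas}

The first lemma is a dichotomy. Either the sphere can be cut repeatedly along short simple closed curves until only tiny pieces remain, and then its width is small, or every point has a distant partner that depends continuously on it.

\begin{lemma}\label{lem:dich}
Let $\theta>0$ and $0<\eps<\theta/20$. Then
\[
\UW(M)\le\theta/2+2\eps\qquad\text{or}\qquad\disp(M)\ge\theta/2-10\eps .
\]
\end{lemma}

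\begin{proof}
Take a triangulation $\mathcal T$ of $M$ by small convex geodesic triangles. Add to its $1$-skeleton one minimizing segment between each pair of its vertices. The result is a finite graph $\Gamma\subset M$. It is $2$-connected, because it arises from the $1$-skeleton by subdividing edges and adding paths with distinct ends.

The added segments cross each triangle along chords, so the faces of $\Gamma$ are convex. The perimeter of a small convex set is at most a constant times its diameter. We may therefore choose $\mathcal T$ so that its triangles, and the faces of $\Gamma$, have diameter and perimeter at most $\eps$. The path metric $d_\Gamma$ of $\Gamma$ agrees with $d$ on the vertices of $\mathcal T$. Any vertex of $\Gamma$ in a triangle is within $d_\Gamma$-distance $2\eps$ of each corner.

Apply Theorem \ref{th:ST} to the dual graph of $\Gamma$, weighted by length. Thus $V$ is the set of faces, and $\kappa(X)$ is the length of the boundary of $X$.

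\medskip
\noindent\emph{First case: there is a tree $Y$ as in} i). By planar duality, each edge $e$ of $Y$ corresponds to a simple closed curve $C_e\subset\Gamma$ of length less than $\theta$. For a closed cell $\sigma$ of $\Gamma$ (a vertex, an edge or a face), let $Y_\sigma$ be the smallest subtree containing all the faces that meet $\sigma$. These subtrees are contractible and increase with $\sigma$. Working cell by cell, we obtain a continuous map $\varphi:M\to Y$ with $\varphi(\sigma)\subset Y_\sigma$.

If $e\subset Y_\sigma$, then $\sigma$ meets both closed sides of $C_e$, so it meets $C_e$. Suppose that $z\in\sigma$ and $z'\in\sigma'$ have the same image $u$. Then $Y_\sigma$ and $Y_{\sigma'}$ share an edge $e$. This is clear unless $u$ has degree $3$, and in that case each subtree contains at least two of the three edges at $u$. Both points are then within $\eps$ of $C_e$, so $d(z,z')\le\theta/2+2\eps$.

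\medskip
\noindent\emph{Second case: there are small sets as in} ii). A closed walk $\gamma$ in $\Gamma$ of length less than $\theta$ is the boundary modulo $2$ of two complementary sets of faces. Let $S(\gamma)$ be the small one. If three such walks satisfy $\gamma+\gamma'+\gamma''=0$ modulo $2$, then
\begin{equation}\label{eq:add}
S(\gamma'')=S(\gamma)\mathbin{\triangle}S(\gamma'),
\end{equation}
since otherwise the three sets would cover $V$.

Let $x$ be a vertex of $\mathcal T$ and $0<\rho\le\theta/2-\eps$. Let $B(x,\rho)$ be the subgraph of $\Gamma$ induced by the vertices with $d_\Gamma(x,\cdot)<\rho$. It is connected, so its complementary regions in $M$ are open disks. Choose a shortest path tree of $B(x,\rho)$ rooted at $x$. Each edge $e$ of $B(x,\rho)$, together with the tree paths to its ends, gives a closed walk $\gamma_e$ of length less than $2\rho+\eps<\theta$.

The edges outside the shortest path tree are dual to a tree whose vertices are the regions. Orient the edge dual to $e$ away from $S(\gamma_e)$. No region has two outgoing edges, because two small sets do not cover $V$. Hence exactly one region lies in none of the sets $S(\gamma_e)$. Call it $Z(x,\rho)$.

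We claim that
\begin{equation}\label{eq:avoid}
Z(x,\rho)\text{ avoids }S(\gamma)\text{ for every closed walk }\gamma\text{ at }x\text{ of length less than }2\rho .
\end{equation}
Such a walk stays in $B(x,\rho)$. Let $e_1,e_2,\dots$ be its edges, and let $\gamma_i$ follow the first $i$ of them and return to $x$ along the tree. Then $\gamma_i$ is no longer than $\gamma$, and $\gamma_{i-1}+\gamma_i=\gamma_{e_i}$ modulo $2$. By \eqref{eq:add}, $S(\gamma)$ is the symmetric difference of the sets $S(\gamma_{e_i})$. This proves the claim, which has two consequences.

First, if $x'$ is equal to $x$ or adjacent to it in $\mathcal T$, and $\rho>2\eps$, then
\begin{equation}\label{eq:nest}
Z(x,\rho)\subset Z(x',\rho-2\eps).
\end{equation}
Indeed $B(x',\rho-2\eps)\subset B(x,\rho)$, so $Z(x,\rho)$ lies in a single region of the smaller graph. The walks that define $Z(x',\rho-2\eps)$ have length less than $2\rho$ when they are based at $x$, so \eqref{eq:avoid} identifies this region.

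Second,
\begin{equation}\label{eq:far}
d(x,Z(x,\rho))\ge\rho-4\eps .
\end{equation}
Indeed, a face at distance less than $\rho-4\eps$ from $x$ has a vertex with $d_\Gamma(x,\cdot)<\rho-\eps$. So it is the small side of a closed walk at $x$ of length less than $2\rho$.

For each $i$-dimensional simplex $\sigma$ of $\mathcal T$ choose a vertex $x_\sigma$, and put $U_\sigma=Z(x_\sigma,\theta/2-(2i+1)\eps)$. These sets are contractible, and they increase with $\sigma$ by \eqref{eq:nest}. Hence there is a continuous map $f:M\to M$ with $f(\sigma)\subset U_\sigma$ for all $\sigma$. By \eqref{eq:far}, it moves every point by at least $\theta/2-10\eps$.
\end{proof}

The other two lemmas describe how $D$ varies with the metric. Let $g_t=e^{2\phi_t}g$ be a smooth family of metrics, defined for $t$ near $0$, with $g_0=g$. For $0<\eps\le1$ consider the action
\[
\Ac_{\eps,t}(c)=\int_0^1\Bigl(|c'|_{g_t}^2+\eps\cos(2\pi u)\,K_t(c(u))\Bigr)du,
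\]
and let $F_{\eps,t}(x,y)$ be its minimum over the curves from $x$ to $y$. The second term serves to prevent a pair of points from sliding freely along a closed geodesic.

The function $F_{\eps,t}(x,y)$ is Lipschitz in $(x,y,t)$ and differs from $d_{g_t}^2$ by $O(\eps)$. Minimizers have uniformly bounded speed and solve
\begin{equation}\label{eq:EL}
2\nabla_uc'=\eps\cos(2\pi u)\nabla K_t .
\end{equation}
They therefore form a relatively compact family in $C^\infty$, and their limits as $\eps\to0$ are minimizing geodesics.

Let $c$ be a minimizer and $v=(\xi,\eta)\in T_xM\oplus T_yM$. Take a variation of $c$ whose field $V$ has end values $\xi$ and $\eta$. Its first variation is
\[
L_c(v)=2\langle\eta,c'(1)\rangle-2\langle\xi,c'(0)\rangle .
\]
If the endpoints move along geodesics, its second variation is
\[
H_c(V)=\int_0^1\Bigl(2|\nabla_uV|^2-2K_t\,|V\wedge c'|^2+\eps\cos(2\pi u)\nabla^2K_t(V,V)\Bigr)du .
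\]
In general one adds to this the value of $L_c$ on the accelerations of the endpoints. Let $h_c(v)\in[-\infty,\infty)$ be the infimum of $H_c(V)$ over the fields with end values $v$. This function is upper semicontinuous in $(t,c,v)$ and bounded above by $C|v|^2$.

\begin{definition}
A \emph{saddle} for $(\eps,t)$ consists of a point $(x,y)$ with $F_{\eps,t}(x,y)=\mm(F_{\eps,t})$, a probability measure $\mu$ on the minimizers from $x$ to $y$, and a $2$-plane $\Pi\subset T_xM\oplus T_yM$, such that
\begin{itemize}
\item[(S1)] $\int c'(0)\,d\mu=0$ and $\int c'(1)\,d\mu=0$;
\item[(S2)] $\langle\xi,c'(0)\rangle=\langle\eta,c'(1)\rangle$ for all $(\xi,\eta)\in\Pi$ and $c\in\supp\mu$;
\item[(S3)] $\int h_c(v)\,d\mu\ge0$ for all $v\in\Pi$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:saddle}
For each $\eps$ and each small $t_1>0$, there are $t\in[0,t_1]$ and a saddle for $(\eps,t)$ such that
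\[
\int\partial_t\Ac_{\eps,t}(c)\,d\mu\le\frac{\mm(F_{\eps,t_1})-\mm(F_{\eps,0})}{t_1}.
\]
\end{lemma}

\begin{proof}
Write $F(p,t)=F_{\eps,t}(p)$. We begin by smoothing this function. A diffeomorphism of $M$ with the standard sphere makes $G=SO(3)\times SO(3)$ act transitively on $N$. For large $\beta$, let $k_\beta$ be a smooth probability density on $G\times\R$ supported within $1/\beta$ of the identity. Put
\[
I(p,t)=\int e^{-\beta F(ap,\,t+b)}\,k_\beta(a,b)\,da\,db,\qquad F^\beta=-\frac1\beta\log I .
\]
Then $F^\beta$ is smooth and $F^\beta-F=O(1/\beta)$.

Fix $(p,t)$. For almost every $(a,b)$, the function $F$ is differentiable at $(ap,t+b)$. The minimizer $c$ there is unique, because the differential of $F$ determines $c'(0)$. Let $\E$ denote the mean over $(a,b)$ for the probability density $I^{-1}e^{-\beta F}k_\beta$. Let $p(s)$ be the geodesic of $(N,g_t\oplus g_t)$ starting at $p$ with unit velocity $v$, and abbreviate $L=L_c(a_*v)$. The curve $ap(s)$ has acceleration $O(1/\beta)$ for the metric $g_{t+b}$. So the remainder
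\[
R(s)=F(ap(s),t+b)-F(ap,t+b)-sL
\]
satisfies $R(s)\le Cs^2$ uniformly, and $\limsup_{s\to0}2R(s)/s^2\le h_c(a_*v)+O(1/\beta)$. Dominated convergence and Fatou's lemma, applied to $I$, give
\begin{equation}\label{eq:soft}
\begin{gathered}
\partial_tF^\beta=\E\,[\partial_t\Ac(c)],\qquad dF^\beta(v)=\E L,\\
\nabla^2F^\beta(v,v)\le\E\,[h_c(a_*v)]-\beta\bigl(\E L^2-(\E L)^2\bigr)+O(1/\beta).
\end{gathered}
\end{equation}

Embed $N$ in $\R^6$. By the theorems of Sard and Fubini, there is a linear form $\ell$ of norm at most $1/\beta$ such that $F^\beta(\cdot,t)+\ell$ is a Morse function for almost every $t$. The function $m(t)=\mm(F^\beta(\cdot,t)+\ell)$ is Lipschitz. We can thus choose such a time $t_\beta\in(0,t_1)$ at which $m$ is differentiable and
\[
m'(t_\beta)\le\frac{m(t_1)-m(0)}{t_1}.
\]
Near $t_\beta$ the critical points form finitely many smooth branches, each of constant signature. By Property \ref{pr:morse}, one branch of signature $(2,2)$ realizes $m(t)$ along a sequence of times tending to $t_\beta$. At its point $p_\beta$ at time $t_\beta$ we then have $F^\beta+\ell=m(t_\beta)$ and $\partial_tF^\beta=m'(t_\beta)$.

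Let $\Pi_\beta$ be a plane on which the Hessian of $F^\beta+\ell$ at $p_\beta$ is positive, and let $\mu_\beta$ be the law of $c$ at $(p_\beta,t_\beta)$. By \eqref{eq:soft}, $\E L=O(1/\beta)$ for every unit vector $v$. As $h$ is bounded above, unit vectors $v\in\Pi_\beta$ also satisfy
\[
\E L^2=O(1/\beta)\qquad\text{and}\qquad\E\,[h_c(a_*v)]\ge-O(1/\beta).
\]
Take a convergent subsequence of $(t_\beta,p_\beta,\Pi_\beta,\mu_\beta)$ as $\beta\to\infty$. These three estimates become (S1), (S2) and (S3), the last by upper semicontinuity. The bound on $m'(t_\beta)$ becomes the inequality of the lemma.
\end{proof}

The constant $\pi^2$ enters in the next lemma. Its source is the identity $\cos^2+\sin^2=1$, much as in Green's bound for the total curvature in terms of the conjugate radius \cite{Gre}.

\begin{lemma}\label{lem:adm}
Let $(x_j,y_j,\mu_j,\Pi_j)$ be saddles for $(\eps_j,t_j)\to(0,0)$, and suppose that $\mu_j$ converges weakly to $\mu$. Then $\mu$ is admissible for $g$.
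\end{lemma}

\begin{proof}
We pass to subsequences freely. We may assume that $(x_j,y_j)\to(x,y)$, that $\Pi_j\to\Pi$, and that $\supp\mu_j$ converges in the Hausdorff sense to a set $\mathcal G\supset\supp\mu$. Then $d(x,y)=D$, and $\mathcal G$ consists of minimizing geodesics from $x$ to $y$. Condition (S1) holds for $\mu$, and (S2) holds for $\Pi$ and every member of $\mathcal G$.

For $v=(\xi,\eta)\in\Pi_j$ and $c\in\supp\mu_j$, write
\[
\tau_c(v)=\langle\xi,c'(0)\rangle=\langle\eta,c'(1)\rangle,\qquad
n_c(v)=(a_c(v),b_c(v))=\bigl(\langle\xi,Jc'(0)\rangle,\langle\eta,Jc'(1)\rangle\bigr).
\]
All quantities attached to $c$ refer to the metric $g_{t_j}$. We use the same notation in the limit. If $(w(0),w(1))=n_c(v)$, then the field
\[
V=\frac{\tau_c(v)\,c'+w\,Jc'}{|c'|^2}
\]
has end values $v$. Suppose that $v$ and $\|w\|_{C^1}$ are bounded. By \eqref{eq:EL} we have $\nabla_uV=w'Jc'/|c'|^2+O(\eps_j)$, and so
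\begin{equation}\label{eq:H}
H_c(V)=2Q_c(w)+O\bigl(\eps_j\|w\|_{C^1}+\eps_j^2\bigr)+\eps_j\int_0^1\cos(2\pi u)\nabla^2K_{t_j}(V,V)\,du .
\end{equation}
For $n=(a,b)\in\R^2$ put $w[n]=\frac{a+b}2+\frac{a-b}2\cos\pi u$. In the limit, (S3) and \eqref{eq:H} give
\begin{equation}\label{eq:star}
\int Q_\gamma\bigl(w[n_\gamma(v)]\bigr)\,d\mu\ge0\qquad\text{for all }v\in\Pi .
\end{equation}

\medskip
\noindent\emph{First case: $\mathcal G$ contains at least three geodesics.} We claim that there are $v_1,v_2\in\Pi$ such that
\begin{equation}\label{eq:iso}
a_\gamma(v_1)^2+a_\gamma(v_2)^2=b_\gamma(v_1)^2+b_\gamma(v_2)^2=1\qquad\text{for all }\gamma\in\mathcal G .
\end{equation}
Each of the unit vectors $e_\gamma=\gamma'(0)/D$ and $f_\gamma=\gamma'(1)/D$ determines $\gamma$. So the $e_\gamma$ span $T_xM$ and the $f_\gamma$ span $T_yM$. By (S2), $\Pi$ is the graph of an isomorphism $A:T_xM\to T_yM$, and $e_\gamma=A^*f_\gamma$.

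If the $f_\gamma$ lie on at least three lines, then $A^*$ preserves the norm on three lines, so $A$ is an isometry. We take $v_i=(\xi_i,A\xi_i)/D$ for an orthonormal basis $\xi_1,\xi_2$.

Otherwise each pair $(e_\gamma,f_\gamma)$ is, up to sign, one of two pairs $(e_1,f_1)$ and $(e_2,f_2)$. Let $2\alpha\in(0,\pi)$ be the angle between $e_1$ and $e_2$, and let $2\alpha'\in(0,\pi)$ be the angle between $f_1$ and $f_2$. Define $v_\pm\in\Pi$ by $\langle\xi,e_1\rangle=1/D$ and $\langle\xi,e_2\rangle=\pm1/D$. For every $\gamma\in\mathcal G$,
\[
|a_\gamma(v_+)|=\tan\alpha,\quad|b_\gamma(v_+)|=\tan\alpha',\quad
|a_\gamma(v_-)|=\cot\alpha,\quad|b_\gamma(v_-)|=\cot\alpha' .
\]
The vectors $v_+$ and $(\tan\alpha\tan\alpha')\,v_-$, divided by $(\tan^2\alpha+\tan^2\alpha')^{1/2}$, satisfy \eqref{eq:iso}. This proves the claim.

For a given $\gamma$, write $w_i=w[n_\gamma(v_i)]=p_i+q_i\cos\pi u$ and $q_\gamma=q_1^2+q_2^2$. By \eqref{eq:iso}, $p_1q_1+p_2q_2=0$ and $p_1^2+p_2^2+q_\gamma=1$. Therefore
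\[
w_1^2+w_2^2+q_\gamma\sin^2\pi u=1,\qquad w_1'^2+w_2'^2+q_\gamma\pi^2\cos^2\pi u=q_\gamma\pi^2,
\]
and
\[
Q_\gamma(w_1)+Q_\gamma(w_2)+q_\gamma\delta_\gamma=q_\gamma\frac{\pi^2}{D^2}-\langle K\rangle_\gamma .
\]
Since $0\le q_\gamma\le1$, inequality \eqref{eq:star} yields $\int\langle K\rangle_\gamma\,d\mu\le\int\max\{0,\pi^2/D^2-\delta_\gamma\}\,d\mu$. This says that $\mu$ is admissible.

\medskip
\noindent\emph{Second case: $\mathcal G$ contains at most two geodesics.} By (S1), $\mathcal G=\{\gamma_1,\gamma_2\}$, each geodesic has mass $\frac12$, and their velocities are opposite at both ends. They are the two halves of a closed geodesic. Write $Q_i=Q_{\gamma_i}$. We have
\[
Q_\gamma(\cos\pi u)+\delta_\gamma=\frac{\pi^2}{D^2}-\langle K\rangle_\gamma,
\]
so there is nothing to prove unless
\begin{equation}\label{eq:neg}
Q_1(\cos\pi u)+Q_2(\cos\pi u)<0 .
\end{equation}
Assume \eqref{eq:neg}. The plane $\Pi$ lies in the $3$-space defined by (S2), on which $(\tau,a,b)=(\tau_{\gamma_1},a_{\gamma_1},b_{\gamma_1})$ are coordinates. The coordinates attached to $\gamma_2$ are their negatives. By \eqref{eq:star} and \eqref{eq:neg},
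\begin{equation}\label{eq:slide}
\text{every vector of }\Pi\text{ with }a+b=0\text{ has }a=b=0 .
\end{equation}

For large $j$, the support of $\mu_j$ splits into two clusters $\mathcal C_j^1$ and $\mathcal C_j^2$ that converge to $\gamma_1$ and $\gamma_2$. Their masses $m_j^i$ tend to $\frac12$. Let $\bar n^i(v)$ be the mean of $n_c(v)$ over $\mathcal C_j^i$. By (S1),
\[
m_j^1\,\bar n^1(v)+m_j^2\,\bar n^2(v)=0 .
\]
As $\Pi_j$ is a plane, it contains a unit vector $v_j$ for which $\bar n^1(v_j)$ has the form $(r_j,-r_j)$. By \eqref{eq:slide}, the limit of the $v_j$ has $a=b=0$ and $\tau\ne0$. From now on $n_c$ and $\bar n^i$ are evaluated at $v_j$, so they tend to $0$ uniformly. For $c\in\mathcal C_j^i$ put $\tilde n_c=n_c-\bar n^i$.

We claim that for $i=1,2$ there is a linear map $W_i:\R^2\to C^1[0,1]$, such that $W_i[n]$ has end values $n$, and
\begin{equation}\label{eq:cluster}
\int_{\mathcal C_j^i}Q_i\bigl(W_i[\tilde n_c]\bigr)\,d\mu_j\le-\int_{\mathcal C_j^i}|\tilde n_c|^2\,d\mu_j\qquad\text{for large }j.
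\end{equation}
This is trivial if $\mathcal C_j^i$ is a single curve for all $j$. So assume that it always contains two curves, and take any sequence of pairs $c\ne\hat c$ in $\mathcal C_j^i$. Both curves solve \eqref{eq:EL} with the same endpoints. Their difference, divided by $|c'(0)-\hat c'(0)|$, subconverges in $C^1$ to a non-zero Jacobi field along $\gamma_i$ that vanishes at both ends. Up to a scalar, there is only one such field. It has the form $z\,J\gamma_i'$, where
\[
z''+D^2K(\gamma_i)\,z=0,\qquad z(0)=z(1)=0 .
\]
Since $\gamma_i$ is minimizing, $z$ has no interior zero, so $z'(0)$ and $z'(1)$ have opposite signs.

Subtracting the equations (S2) for $c$ and $\hat c$, we see that the linear form
\[
\lambda(a,b)=z'(1)\,b-z'(0)\,a
\]
vanishes on $\Pi$. If $z'(1)=-z'(0)$, then $a+b=0$ on the whole plane $\Pi$, which contradicts \eqref{eq:slide}. Hence
\[
\lambda\bigl(z'(0),z'(1)\bigr)=z'(1)^2-z'(0)^2\ne0 .
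\]
The limit of the $v_j$ has $\tau\neq0$, so $(n_c-n_{\hat c})/|c'(0)-\hat c'(0)|$ subconverges to a non-zero multiple of $(z'(0),z'(1))$. The sequence of pairs was arbitrary. Thus there is $c_0>0$ such that $|\lambda(n_c-n_{\hat c})|\ge c_0|n_c-n_{\hat c}|$ for all $c,\hat c\in\mathcal C_j^i$ and all large $j$. Squaring and integrating over $c$ and $\hat c$ gives
\[
\int_{\mathcal C_j^i}\lambda(\tilde n_c)^2\,d\mu_j\ge c_0^2\int_{\mathcal C_j^i}|\tilde n_c|^2\,d\mu_j .
\]
Put $W_i[n]=w[n]-\Lambda\lambda(n)z$. Integration by parts shows that
\[
Q_i(W_i[n])=Q_i(w[n])-2\Lambda\lambda(n)^2/D^2,
\]
so \eqref{eq:cluster} holds when the constant $\Lambda$ is large.

We now test (S3) at $v_j$ with the fields $V_c$ given by $w_c=w[\bar n^i]+W_i[\tilde n_c]$ for $c\in\mathcal C_j^i$. Let $\rho_j^2=\int|n_c|^2\,d\mu_j$. Replacing $Q_c$ by $Q_i$ changes $\int Q_c(w_c)\,d\mu_j$ by $o(\rho_j^2)$. After this replacement the cross terms vanish, because $\tilde n_c$ has mean zero on each cluster. By \eqref{eq:cluster} and \eqref{eq:neg},
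\[
\int Q_c(w_c)\,d\mu_j\le\frac{r_j^2}{2}\bigl(Q_1(\cos\pi u)+Q_2(\cos\pi u)\bigr)-\int|\tilde n_c|^2\,d\mu_j+o(\rho_j^2)\le-c_1\rho_j^2
\]
for some $c_1>0$. Then (S3) and \eqref{eq:H} give
\[
0\le-2c_1\rho_j^2+C\eps_j\rho_j+C\eps_j^2+\eps_j\int\!\!\int_0^1\cos(2\pi u)\nabla^2K_{t_j}(V_c,V_c)\,du\,d\mu_j .
\]
The first three terms add up to at most $C'\eps_j^2$. The fields $V_c$ converge to $\pm\tau D^{-2}\gamma_i'$. Dividing by $\eps_j$ and passing to the limit, we get
\[
\sum_{i=1}^2\int_0^1\cos(2\pi u)\,(K\circ\gamma_i)''\,du\ge0 .
\]
Integrate twice by parts. The boundary terms of $\gamma_1$ and $\gamma_2$ cancel, so $\sum_i\int_0^1\cos(2\pi u)K(\gamma_i)\,du\le0$. Finally, $1=\cos2\pi u+2\sin^2\pi u$ gives
\[
\langle K\rangle_\gamma=\int_0^1\cos(2\pi u)K(\gamma)\,du+\frac{\pi^2}{D^2}-2\delta_\gamma .
\]
Hence $\int(\langle K\rangle_\gamma+2\delta_\gamma)\,d\mu\le\pi^2/D^2$, and $\mu$ is admissible.
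\end{proof}

\section{The width of spheres}\label{sec:spheres}

We begin with the formula for the width.

\begin{theorem}\label{th:dual}
Every Riemannian two-sphere satisfies $\UW(M)=\disp(M)$.
\end{theorem}

\begin{proof}
One inequality is Property \ref{pr:easy}. If $\disp(M)<\UW(M)$, choose $\theta/2$ strictly between the two. For small $\eps$ this contradicts Lemma \ref{lem:dich}.
\end{proof}

The other two lemmas combine into a first variation inequality for $D$.

\begin{proposition}\label{prop:var}
Let $g_t=e^{2\phi_t}g$ be a smooth family with $\phi_0=0$, and let $\psi=\partial_t\phi_t|_{t=0}$. There is an admissible measure $\mu$ for $g$ such that
\[
\liminf_{t\to0^+}\frac{D(g_t)^2-D(g)^2}{t}\ge2D(g)^2\int\langle\psi\rangle_\gamma\,d\mu .
\]
\end{proposition}

\begin{proof}
Take times $s_j\to0^+$ that realize the lower limit. Apply Lemma \ref{lem:saddle} with $t_1=s_j$ and $\eps=s_j^2$. Since $\mm(F_{\eps,t})=D(g_t)^2+O(\eps)$, the right-hand sides in that lemma tend to the lower limit. A subsequence of the measures converges to a measure $\mu$, which is admissible by Lemma \ref{lem:adm}. Along this subsequence the left-hand sides tend to $2D^2\int\langle\psi\rangle_\gamma\,d\mu$.
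\end{proof}

We can now prove the main result.

\begin{theorem}\label{th:main}
Every Riemannian two-sphere satisfies
\[
\UW(M)\le\frac{\sqrt\pi}{2}\sqrt{\area(M)} .
\]
Equality holds if and only if $M$ has constant curvature.
\end{theorem}

\begin{proof}
Let $g_t$, $0\le t<T$, be the Ricci flow starting from $g$. The function $D(g_t)^2$ is locally Lipschitz. Apply Proposition \ref{prop:var} at a time $t>0$, where $\psi=-K_t$. By admissibility, the lower right derivative of $D(g_t)^2$ is at least $-2\pi^2$. So $D(g_t)^2+2\pi^2t$ is non-decreasing. By \eqref{eq:dispD} and Theorem \ref{th:RF}, $D(g_t)\to0$ as $t\to T$. Together with Theorem \ref{th:dual}, this gives
\begin{equation}\label{eq:chain}
\UW(M)^2=\disp(M)^2\le D(g)^2\le2\pi^2T=\frac\pi4\area(M).
\end{equation}
On a round sphere, the antipodal map shows that equality holds.

Conversely, suppose that equality holds for $g$. Then $D^2=\frac\pi4\area(M)$. Write $\bar\psi$ for the mean of a function $\psi$ over $M$. By the Gauss--Bonnet formula, $\bar K=\pi^2/D^2$. Inequality \eqref{eq:chain} holds for each metric $e^{2t\psi}g$, so the lower limit in Proposition \ref{prop:var} is at most $2D^2\bar\psi$. Hence for every smooth $\psi$ there is an admissible measure with $\int\langle\psi\rangle_\gamma\,d\mu\le\bar\psi$.

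Let $\chi\ge0$ be a smooth function that is not identically zero, and take $\psi=-K-s\chi$ with $s>0$. The resulting measure $\mu_s$ satisfies
\[
s\Bigl(\int\langle\chi\rangle_\gamma\,d\mu_s-\bar\chi\Bigr)\ge\frac{\pi^2}{D^2}-\int\langle K\rangle_\gamma\,d\mu_s\ge\int\min\Bigl\{\delta_\gamma,\frac{\pi^2}{D^2}\Bigr\}d\mu_s\ge0 .
\]
Let $\mu_0$ be a weak limit of these measures as $s\to0$. Then $\int\langle\chi\rangle_\gamma\,d\mu_0\ge\bar\chi>0$, and $\delta_\gamma=0$ on the support of $\mu_0$. So some minimizing geodesic $\gamma$ of length $D$ meets the support of $\chi$ and has $\delta_\gamma=0$.

For this geodesic, $\sin\pi u$ minimizes $Q_\gamma$ among the functions that vanish at both ends. It therefore solves the Jacobi equation, which means that $K=\pi^2/D^2$ along $\gamma$. The support of $\chi$ can be placed in any open set, so $K$ is constant.
\end{proof}

\begin{remark}
In the first case of Lemma \ref{lem:dich}, the map that we construct goes to a tree, and any two points of a fiber lie near one simple closed curve of length less than $\theta$. By \eqref{eq:chain}, this case occurs whenever $\theta>\sqrt{\pi\area(M)}$ and $\eps$ is small. Note also that \eqref{eq:chain} contains Berger's inequality, with $4/\pi$ in place of $1/2$.
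\end{remark}

\section{The width of complete planar surfaces}\label{sec:planar}

A surface of finite area has short curves near infinity. Cutting along them reduces the non-compact case to that of spheres.

\begin{theorem}\label{th:planar}
Let $\Sigma$ be a complete connected Riemannian surface homeomorphic to an open subset of the sphere. Then
\[
\UW(\Sigma)\le\frac{\sqrt\pi}{2}\sqrt{\area(\Sigma)} .
\]
\end{theorem}

\begin{proof}
We may assume that $\Sigma$ is non-compact and has finite area $A$. Fix $\eps>0$ and a proper smooth Lipschitz function $\Sigma\to[0,\infty)$. By the coarea formula and Sard's theorem, it has regular values $r_1<r_2<\cdots$ tending to infinity whose level sets have length at most $\eps$. These level sets cut $\Sigma$ into compact planar pieces, each with boundary of total length at most $2\eps$.

Let $P$ be one of the pieces. Attach to each of its boundary circles a round hemisphere with the same boundary length. We obtain a sphere $\hat P$ of area at most $A+\eps^2$. Its metric is continuous, and the inequality of Theorem \ref{th:main} extends to continuous metrics by uniform approximation. So there is a map $\varphi$ from $\hat P$ to a finite graph with fibers of diameter at most
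\[
w=\tfrac12\sqrt{\pi(A+\eps^2)}+\eps .
\]
A path across a hemisphere can be replaced by a boundary arc that is no longer. Hence $d_\Sigma\le d_{\hat P}$ on $P$.

Choose disjoint collars $S^1\times[0,2]$ of the boundary circles $S^1\times\{0\}$ of $P$, each within distance $\eps$ of its circle. Define a map $q$ to $\hat P$ as follows. It is the identity outside the collars. It stretches each annulus $S^1\times[1,2]$ over the union of the collar and the hemisphere, and sends $S^1\times\{1\}$ to the pole. This map moves points by at most $3\eps$ in $\hat P$.

Extend $\varphi\circ q$ to $P$ by projecting each annulus $S^1\times[0,1]$ onto a new edge. For each cutting circle, identify the free ends of the two edges coming from its two sides. We obtain a continuous map from $\Sigma$ to a locally finite graph with fibers of diameter at most $w+6\eps$. Let $\eps\to0$.
\end{proof}

\section{The sphere with a cusp and other examples}\label{sec:ex}

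The constant in Theorem \ref{th:planar} is optimal even among complete planes. Remove a disk of radius $\eps$ from the unit sphere, and attach a cusp of area $O(\eps)$. This changes distances between the remaining points by $O(\eps)$. A map from the resulting plane to a graph lifts to the universal cover of the graph, and the lift has smaller fibers. So it suffices to consider maps to trees.

Restrict such a map to the round part. The image of the boundary circle is a subtree, so we can extend the map over the missing disk with values in that subtree. The image of the extended map is a finite tree, which embeds in $\R^2$. By the Borsuk--Ulam theorem, two antipodal points have the same image. If one of them lies in the disk, replace it by a point of the boundary circle with the same image. This shows that the width is at least $\pi-O(\eps)$, while the area is $4\pi+O(\eps)$.

The inequality does not hold for surfaces with boundary. By Lebesgue's covering theorem, every map from the unit square to a graph has a fiber that meets two opposite sides. The square therefore has area $1$ and width at least $1>\sqrt\pi/2$.

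For closed orientable surfaces of positive genus our argument does not apply, since Lemma \ref{lem:dich} uses planarity and the Ricci flow does not become extinct. We do not know whether the constant $\sqrt\pi/2$ holds for them.

\end{document}
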